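# A Short Proof of the Palis–Yoccoz Theorem on Non-Uniformly Hyperbolic Horseshoes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a smooth family of surface diffeomorphisms that unfolds a quadratic heteroclinic tangency of a horseshoe. Palis and Yoccoz proved that, if the dimension of the horseshoe does not exceed one by too much, the resulting invariant set is a non-uniformly hyperbolic horseshoe for most parameters. It carries geometric invariant measures with non-zero Lyapunov exponents, and its stable and unstable sets have zero area. We give a short proof under the same hypotheses. The useful iterates are singled out by a local rule on itineraries, and the parameters are selected by two first-moment estimates and a union bound.

## 1 Introduction

### 1.1 The Context

What happens after a horseshoe acquires a tangency depends on its Hausdorff dimension. Newhouse [N] found that the unfolding can produce infinitely many sinks or sources. Below dimension one such behaviour is rare, since uniform hyperbolicity has full density at the bifurcation [NP, PT1]. Above dimension one this is generically false [PY1]. Palis and Yoccoz [PY3] showed that, in an explicit range of dimensions, a non-uniform kind of hyperbolicity still has full density. Their proof fills about two hundred pages, and the later work known to us [Ma, MP, MPY] takes their construction as its starting point.

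The proof given here uses no result of those papers, but it owes many ideas to them. From [PY2, PY3] we take:

- implicit representations, and simple and parabolic composition;
- the superexponential scales and the requirement that bicritical iterates be thin;
- the counting of children, and the averaging over parameters at each end of an iterate separately;
- prime iterates, and the outline of the dimension and area estimates.

Berger [B] has used words to encode affine-like iterates of Hénon-like maps.

Two changes make the argument short.

First, a passage through the fold is allowed when a certain finite *window* appears around it in the itinerary. This rule replaces the transversality relation of [PY3], together with the concavity, coherence and structure theorems proved for it.

Second, we split each continuation of an itinerary into *links*, whose total weight is small. This is a finite version of the decomposition by parabolic cores, which [PY3] uses after the parameters have been chosen. Used during the selection, it counts bicritical iterates directly. It thereby replaces the long induction on conditions (SR3) in Section 9 of [PY3].

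### 1.2 The Setting and a First Statement of the Theorem

Let $f$ be a $C^\infty$ diffeomorphism of a surface. Let $K$ be a horseshoe of $f$, that is, an infinite basic set which is neither an attractor nor a repellor. Let $d_s^0,d_u^0\in(0,1)$ be the transverse Hausdorff dimensions of $W^s(K)$ and $W^u(K)$. The hypotheses are the following.

**(H1)** The points $p_s,p_u\in K$ are periodic and have distinct orbits.

**(H2)** $W^s(p_s)$ and $W^u(p_u)$ are quadratically tangent at a point $q\notin K$.

**(H3)** $K\cup\mathcal O(q)$ is the maximal invariant set of $U\cup V$, where $U,V$ are neighbourhoods of $K$ and of the orbit $\mathcal O(q)$. We take $U\cup V$ compact.

**(H4)** $(d_s^0+d_u^0)^2+\max(d_s^0,d_u^0)^2<d_s^0+d_u^0+\max(d_s^0,d_u^0)$.

Let $(g_t)$ be any smooth family with $g_0=f$ that unfolds the tangency with non-zero speed, creating two intersections for $t>0$. Put $\Lambda_t=\bigcap_{n\in\mathbb Z}g_t^{-n}(U\cup V)$. A property holds for *most* $t$ if the set of $t>0$ where it holds has density one at $0$.

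**Main Theorem** (Palis–Yoccoz). *Under (H1)–(H4), for most $t$ the set $\Lambda_t$ is a non-uniformly hyperbolic horseshoe:*

*(A) $W^s(\Lambda_t)$ and $W^u(\Lambda_t)$ have zero area, so $\Lambda_t$ contains no attractor and no repellor;*

*(B) $\Lambda_t$ carries geometric invariant measures of Sinai–Ruelle–Bowen type, one for each direction of time, with non-zero Lyapunov exponents.*

As in [PY3], "geometric" means that the measure comes from a Gibbs measure which gives a stable strip of width $\varrho$ a mass comparable to $\varrho^{d_s}$. Here $d_s$ is the dimension of $\Lambda_t$ along unstable curves. Theorem 3, at the end of the paper, is the detailed statement.

Two complements proved in [PY3] are not needed for the theorem, and we do not discuss them. They are the Lipschitz regularity of stable holonomy and the countability of tangencies on an unstable curve.

### 1.3 A Summary of the Paper

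Sections 2 and 3 fix charts and constants. Section 4 defines the admissible words and shows that they give affine-like iterates. Section 5 counts them, assuming that bicritical words are thin. Section 6 proves that this assumption holds at every scale for most parameters. Section 7 builds the measures, and Section 8 shows that the rest of the dynamics is negligible.

Besides classical uniformly hyperbolic theory and basic ergodic theory, we use one outside result. It is an existence theorem for Gibbs measures, stated in Subsection 7.2.

## 2 Markov Rectangles and the Fold

We write $g=g_t$ and $\Lambda=\Lambda_t$. The parameter ranges over $I_0=[\varepsilon,2\varepsilon)$, with $\varepsilon$ small.

### 2.1 Charts

Choose disjoint rectangles $R_a$, $a\in\mathcal A$, whose interiors cover the continuation $K_t$ of $K$ and induce a Markov partition of it. Their union $R$ lies in $U$. They carry coordinates $(x,y)$ depending smoothly on $t$, and their sides have length at most one.

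Each non-empty set $R_a\cap g^{-1}R_{a'}$ is a vertical strip avoiding the vertical sides of $R_a$. Its image is a horizontal strip avoiding the horizontal sides of $R_{a'}$. On it, $g(x_0,y_0)=(x_1,y_1)$ is equivalent to
$$x_0=A(y_0,x_1),\qquad y_1=B(y_0,x_1),$$
where $|A_x|+|A_y|<1$ and $|B_x|+|B_y|<1$. We call $(A,B)$ an *implicit representation*, and such an iteration a *step*.

The rectangles are chosen so that $\mathcal O(q)$ lies in the interior of $R$, except for points $f^i(q_u)$, $0<i<N$, which lie outside $R$. Here $N\ge2$. Put $q_s=f^N(q_u)$ and $G=g^N$.

By the Morse lemma with a parameter, after a smooth change of $t$ there is a chart $(\xi,y)\in[-h,h]^2$ at $q_u$ in which the local pieces of $W^u(p_u)$ and $W^s(p_s)$ are $\{y=0\}$ and $\{y=t-\xi^2\}$. This is the *exit chart*. We define the *entry chart* $(x,\xi)$ at $q_s$ by requiring
$$G(\xi,y)=(t-\xi^2-y,\ \xi).\tag{2.1}$$
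The *tongue* is $L=\{0\le y\le t-\xi^2\}$.

Reversing time exchanges $x$ and $y$, $A$ and $B$, and stable and unstable objects. **Every definition and statement below is meant together with its mirror image.**

### 2.2 Markov Words

A *Markov word* $w=a_0\dots a_n$ is the itinerary of $n=n(w)\ge0$ consecutive steps. The map $g^n$ sends the corresponding vertical strip $P_w$ onto a horizontal strip $Q_w$. Let $|P_w|$ be the largest horizontal width of $P_w$, and $|Q_w|$ the largest vertical width of $Q_w$.

Let $c_0$ be the longest initial part of the future itinerary of $q_s$ such that $G(L)\subset P_{c_0}$ for all $t\in I_0$. Define $b_0$ symmetrically from the past of $q_u$, so that $L\subset Q_{b_0}$. Then $|P_{c_0}|\asymp|Q_{b_0}|\asymp\varepsilon$, and both words have length comparable to $\log(1/\varepsilon)$.

By (H1), the common subwords of $b_0$ and $c_0$ have bounded length. Hence there is $\alpha>0$, independent of $\varepsilon$, such that
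$$|P_{b_0}|\le\varepsilon^\alpha,\qquad |P_w|\le\varepsilon^{1+\alpha}\ \text{ if $w$ begins with $c_0$ and ends with $b_0$.}\tag{2.2}$$

The map $g^n|P_w$ has an implicit representation $(A,B)=(A^w,B^w)$. If $w$ begins with $c_0$, we may use the entry chart at its start. If it ends with $b_0$, we may use the exit chart at its end. In all cases the subscripts $y$ and $x$ denote derivatives in the first and second argument.

We use the following classical facts about horseshoes (see [PT2]). They hold uniformly in $w$ and $t$, in all these charts.

**(M1)** For some $\lambda_1<1$, we have $|A_y|,|B_x|\le\lambda_1$ and $0<|A_x|,|B_y|\le C\lambda_1^n$. The *distortion* is bounded: this means that $A_{yy}$, $B_{xx}$ and the $x$- and $y$-derivatives of $\log|A_x|$ and $\log|B_y|$ are bounded.

**(M2)** $A_{yt}=O(1)$ and $\partial_t\log|A_x|=O(n+1)$.

**(M3)** In the entry chart, $A_y$, $A_{yy}$ and $A_t$ tend to $0$ with $\varepsilon$.

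**(M4)** For fixed $s>d_s^0$ and small $\varepsilon$, we have $\sum_w\sup_t|P_w|^s\le C$. For fixed $s<d_s^0$ and small $\varepsilon$, the sum $\sum_{n(w)=n}|P_w|^s$ grows exponentially.

The first two follow by differentiating the uniform contraction whose fixed point is the orbit with given $y_0,x_n,t$. The third is the inclination lemma with a parameter, the limit leaf being $\{x=0\}$ for every $t$. The fourth is Bowen's dimension formula.

### 2.3 Orbits Near the Cycle

A *passage* is an application of $G$ at a point of the exit chart that lies in $Q_{b_0}\cap G^{-1}P_{c_0}$. This set contains $L$ and shrinks to $q_u$ as $\varepsilon\to0$. Let $S$ be the set of points of $R$ whose forward orbit consists of steps and passages.

**Lemma 1.** *A point of $R$ is in $\Lambda$ if and only if its full orbit consists of steps and passages. Moreover $W^s(\Lambda)\subset\bigcup_{n\ge0}g^{-n}S$.*

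*Proof.* Steps and passages stay in $U\cup V$. Conversely, by (H3), $\Lambda$ lies in an arbitrarily small neighbourhood of $K\cup\mathcal O(q)$ when $\varepsilon$ is small. A forward orbit in that neighbourhood can leave $R$ only near $q_u$. It suffices to show that every exit after the first takes place in $L$, that is, with $x,y\ge0$ in (2.1).

At $t=0$, consider the unstable separatrix of $p_s$ on the side $x<0$. It contains no point of $K$. Otherwise stable leaves of $K$ would accumulate on $\{x=0\}$ from that side and cut the parabola $x=-\xi^2$, contrary to (H3). By (H1) it contains no point of $\mathcal O(q)$ either.

A fundamental domain of this separatrix is therefore at positive distance from $K\cup\mathcal O(q)$. A point near $q_s$ with $x<0$ later comes close to that domain, so it is excluded. The mirror argument excludes $y<0$ at every exit that is preceded by another one. ∎

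## 3 Constants and Parameter Intervals

Choose $s\in(d_s^0,1)$ and $u\in(d_u^0,1)$, and put
$$\chi=s+u-1,\qquad\sigma=\chi s/u,\qquad\sigma'=\chi u/s,\qquad\zeta=1-\min(s,u).$$
We require
$$\chi>0,\qquad\sigma<d_s^0,\qquad\sigma'<d_u^0,\qquad\kappa:=\zeta-2\max(\sigma,\sigma')>0.\tag{3.1}$$
The last inequality is (H4) for $(s,u)$, rearranged. If $d_s^0+d_u^0\ge1$, take $(s,u)$ close to $(d_s^0,d_u^0)$. Otherwise take $s+u$ slightly above one. Since $\chi^2=\sigma\sigma'$, we also have $\zeta-2\chi\ge\kappa$, and in particular $\chi<1/2$.

Decrease $\alpha$ so that $\alpha\le\min(s/u,u/s)$, and set
$$\beta=1+\alpha\kappa/6 .$$
Next choose $\eta>0$ small, and finally $\varepsilon$ small. The scales are
$$r_0=\varepsilon,\qquad r_{k+1}=r_k^{1+\eta}.$$
For each fixed $\theta>0$, the sum $\sum_kr_k^\theta$ tends to $0$ with $\varepsilon$.

For $t\in I_0$, let $I_k$ be the dyadic subinterval of $I_0$ that contains $t$ and has length in $(r_k/2,r_k]$. We write $\mathbb P$ and $\mathbb E$ for normalized Lebesgue measure on $I_0$ and its expectation.

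The constants in $C$, $O(\cdot)$ and $\asymp$ do not depend on $\varepsilon$, $t$, the level or the word. We write
$$X\lesssim_kY\quad\text{if}\quad X\le r_k^{-H\eta}\,Y,$$
where $H$ is such a constant and is **also independent of $\eta$**. This notation absorbs constants, powers of $k$ and $\log(1/r_k)$, and bounded powers of $r_k/r_{k+1}$.

## 4 Classes of Affine-Like Iterates

### 4.1 Windows and Admissible Words

A *word* is a finite string of Markov words separated by signs $+$ or $-$. Each sign stands for a passage and contributes $N$ to the length $n(w)$. If $w$ begins with the last letter of $v$, then $vw$ denotes their concatenation, with that letter written once. A pair $(v,w)$ *extends* $(b,c)$ if $v$ ends with $b$ and $w$ begins with $c$.

Suppose that $(v,w)$ extends $(b_0,c_0)$ and that both words have implicit representations. Use the exit chart at the end of $v$ and the entry chart at the start of $w$. By (2.1), the orbits that follow $v$, make a passage and follow $w$ correspond to the zeros of
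$$\Phi_{v,w}(\xi)=t-\xi^2-B^v(y,\xi)-A^w(\xi,x).$$
Here $y$ and $x$ are the free coordinates at the two outer ends. Put $\delta_{v,w}(y,x,t)=\max_\xi\Phi_{v,w}$.

We now define, by induction on $k$, a class of words $\mathcal R_k$ and a set of *critical pairs* $\mathcal C_k$. Both depend only on $I_k$. Proposition 1 supplies, at each stage, the representations needed for the next. We write $|P_w|_k=\sup_{t\in I_k}|P_w|$.

**Definition.** The class $\mathcal R_0$ consists of the Markov words, and $\mathcal C_0=\{(b_0,c_0)\}$. We call $c_0$ the head, $b_0$ the tail and $(b_0,c_0)$ the pair of level $0$. Let $k\ge1$.

1. A *head of level $k$* is a word $c$ with three properties: it is in $\mathcal R_{k-1}$, it begins with the head of a pair in $\mathcal C_{k-1}$, and $|P_c|_k\le r_{k+1}$. We also require that no proper prefix of $c$ have all three. *Tails* are the mirror images of heads.
2. A *pair of level $k$* consists of a tail $b$ and a head $c$ of level $k$ such that $(b,c)$ extends a member of $\mathcal C_{k-1}$.
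3. Such a pair is a *window* if $\delta_{b,c}\ge r_k$ for all $y,x$ and all $t\in I_k$. It is *discarded* if $\delta_{b,c}<0$ for all these values. Otherwise it belongs to $\mathcal C_k$.
4. A word belongs to $\mathcal R_k$ if each of its signs is the middle sign of a subword $b\pm c$, where $(b,c)$ is a window of level at most $k$.

Words of the increasing classes $\mathcal R_k$ are called *admissible*. The head and the tail of a pair in $\mathcal C_k$ are *$k$-critical*. A word is *$k$-bicritical* if it begins with a $k$-critical head and ends with a $k$-critical tail.

For each window, fix one value of $(y,x)$ and let $\xi^*(t)$ be the point where $\Phi_{b,c}$ is maximal. An orbit *follows* an admissible word $w$ if it makes the prescribed steps and passages and, at each passage, $\xi-\xi^*$ has the prescribed sign. The sets of initial and final points of these orbits are $P_w$ and $Q_w$.

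The *parent* of an admissible word is its longest admissible proper prefix. This defines *children* and *descendants*. A word counts as a descendant of itself.

**Lemma 2.**

*(a) A word begins with at most one head of each level. If it begins with a head of level $k$, it begins with a $j$-critical head for every $j<k$. Each sign of an admissible word has exactly one window, whose level we call the level of the sign.*

*(b) Cutting an admissible word at a sign of highest level leaves two admissible words.*

*(c) The children of $v$ are its extensions by one step, and the words $v\pm c$ such that $(b,c)$ is a window and $v$ ends with $b$.*

*(d) If an orbit follows two admissible words during two time intervals, their letters, signs and windows agree at all common times. In particular, if $P_v$ meets $P_w$, one of $v,w$ is a prefix of the other.*

*Proof.* (a) The first claim is the minimality of heads, and the second follows by induction. Suppose a sign had two windows, of levels $j\le k$. If $j=k$ they coincide. If $j<k$, the second extends a pair of $\mathcal C_j$, which must equal the first. This is impossible, since a window is not critical.

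(b) In a window of level $j$, all signs but the middle one have level less than $j$. So a sign of highest level lies in no window other than its own.

(c) If $v$ is followed by a sign with window $(b,c)$, then $v\pm c$ is admissible. Every admissible prefix that contains this sign must contain $c$.

(d) The orbit determines the letters and the times of passage. Suppose that the signs or windows differ at some common passage. Choose one where the smaller of the two levels, say $j$, is minimal. One word has there a window $(b,c)$ of level $j$, and the other extends a pair $(b',c')$ of level $j$. By minimality, the words agree at their common signs inside $b$ and $c$. By (a), $(b,c)=(b',c')$. So the windows agree, and then so do the signs. ∎

The *depth* of a word is the highest level of its signs. Markov words have depth $0$.

### 4.2 Cone Condition and Distortion

**Proposition 1.** *There is $\lambda<1$ with the following property. For $w\in\mathcal R_k$ and $t\in I_k$, the map $g^{n(w)}:P_w\to Q_w$ has an implicit representation in each of the charts allowed in Subsection 2.2. It is smooth in $t$, has uniformly bounded distortion, and satisfies $|A_y|,|B_x|\le\lambda$. In the entry chart, $|A_y|,|A_{yy}|\le1/4$.*

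We first record some consequences, which the induction uses for shorter words.

Bounded distortion gives $|A_x|\asymp|P_w|$ and $|B_y|\asymp|Q_w|$. This is true in every chart, because the leaves $A(\cdot,x)$ and $B(y,\cdot)$ have bounded slope in each. With $n=n(w)$, it follows that on $P_w$
$$\|Dg^n\|\asymp|P_w|^{-1},\qquad\|(Dg^n)^{-1}\|\asymp|Q_w|^{-1},\qquad|\det Dg^n|\asymp|Q_w|/|P_w|.\tag{4.1}$$

Also $\Phi=-\xi^2+O(\varepsilon)$ and $-5/2\le\Phi''\le-3/2$. Finally, if $(v,w)$ extends $(b,c)$, then $Q_v\subset Q_b$ and $P_w\subset P_c$. Therefore
$$\Phi_{v,w}-\Phi_{b,c}=O(|Q_b|+|P_c|),\tag{4.2}$$
whatever outer coordinates are used in the two terms.

*Proof.* We show by induction on the length that the four functions
$$A_y,\qquad A_{yy},\qquad\partial_y\log|A_x|,\qquad\partial_y\log|B_y|\tag{4.3}$$
exceed their bounds in (M1) and (M3) by at most $\sum_{1\le i\le j}r_i^{\eta/2}$, where $j$ is the depth. The mirror statement is proved at the same time. Since this sum is small, the proposition follows.

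Let $j\ge1$, and cut $w=w_0\pm w_1$ at a sign of level $j$. Denote the representations of the two parts by $(A^0,B^0)$ and $(A^1,B^1)$. Then $B^0_y$ and $A^1_x$ are $O(r_{j+1})$.

By (4.2), $\Phi_{w_0,w_1}(\xi^*)\ge r_j/2$. Thus $\Phi_{w_0,w_1}$ has exactly one zero on each side of $\xi^*$. At the zero $\xi(y,x,t)$ chosen by the sign,
$$\rho:=-\Phi'=2\xi+B^0_x+A^1_y\quad\text{satisfies}\quad|\rho|\ge C^{-1}r_j^{1/2}.$$
The representation of $w$ is $A=A^0(y,\xi)$, $B=B^1(\xi,x)$. Implicit differentiation gives
$$\begin{gathered}\xi_y=-\frac{B^0_y}{\rho},\qquad\xi_t=\frac{1-B^0_t-A^1_t}{\rho},\\
A_x=-\frac{A^0_xA^1_x}{\rho},\qquad B_y=-\frac{B^0_yB^1_y}{\rho},\qquad A_y=A^0_y-\frac{A^0_xB^0_y}{\rho}.\end{gathered}\tag{4.4}$$

We have $\rho_y=(2+B^0_{xx}+A^1_{yy})\xi_y+B^0_{xy}$, and $B^0_{xy}=O(B^0_y)$ by bounded distortion. Hence $\xi_y$ and $\rho_y/\rho$ are both $O(r_{j+1}/r_j)=O(r_j^\eta)$.

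Differentiating (4.4) in $y$, we find that each function in (4.3) differs by $O(r_j^\eta)$ from the same function for $w_0$. If we cut at the first sign of level $j$, then $w_0$ has depth less than $j$, and the bound follows. For the mirror functions, cut at the last such sign. ∎

### 4.3 Widths and Lengths

**Proposition 2.**

*(a) $|P_{vw}|\asymp|P_v||P_w|$. For a child through a window of level $j$, $|P_{v\pm c}|\le r_j^{1/2}|P_v|$. If $w$ is $m$ generations below $v$, then $|P_w|\le C\lambda^m|P_v|$.*

*(b) $n(w)\le C|P_w|^{-\eta/3}$.*

*Proof.* (a) The first claim follows from $A_x^{vw}=A^v_xA^w_x/(1-B^v_xA^w_y)$. The second follows from (4.4), which applies at any sign whose two sides are admissible. For the third, a run of $m'$ steps contributes a factor $C\lambda^{m'}$, and each factor $r_j^{1/2}$ absorbs one constant $C/\lambda$.

(b) Let $L_k$ be $N$ plus the greatest length of a head of level at most $k$. A head that first appears at level $k\ge1$ has a parent $v$ with $|P_v|_k>r_{k+1}$. By (a), it lies at most $C\log(1/r_k)$ generations below its first letter, and each generation adds at most $L_{k-1}$ to the length. As $\log(1/r_k)=(1+\eta)^k\log(1/\varepsilon)$, we get, for small $\varepsilon$,
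$$L_k\le\big(C\log(1/r_k)\big)^{k+1}\le r_k^{-\eta/8}.$$

A general word $w$ has $O(1+\log|P_w|^{-1})$ generations. If one of them uses a window of level $j$, then $r_j\ge|P_w|^2$ by (a). So each adds at most $|P_w|^{-\eta/4}$ to the length. ∎

### 4.4 Dependence on the Parameter

**Proposition 3.**

*(a) If $v,w\in\mathcal R_k$ and $(v,w)$ extends a pair of level $k$, then $\frac12\le\partial_t\delta_{v,w}\le\frac32$ on $I_k$. For $(b,c)\in\mathcal C_k$, we have $\delta_{b,c}=O(r_k)$ throughout $I_k$.*

*(b) If $w\in\mathcal R_k$ and $|P_w|_{k+1}>r_{k+2}$, then $|P_w|\ge r_{k+2}/2$ throughout $I_{k+1}$.*

*Proof.* (a) Let $w\in\mathcal R_k$ have depth $j$ and begin with a head of level $k$. We claim that, in the entry chart, $|A_t|$ exceeds its bound in (M3) by at most $\sum_{1\le i\le j}r_i^{1/2}$. In particular $|A_t|\le1/4$. We prove this and its mirror image for all $k$, by induction on the length.

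Cut $w=w_0\pm w_1$ at the first sign of level $j$. Both parts are in $\mathcal R_j$, and they extend a pair of level $j$. By induction and (4.4), $\xi_t=O(r_j^{-1/2})$. The head of level $j$ with which $w$ begins contains no sign of level $j$, so it is a prefix of $w_0$. Hence
$$A_t-A^0_t=A^0_x\,\xi_t=O\big(r_{j+1}r_j^{-1/2}\big).$$
As $w_0$ has depth less than $j$, this proves the claim.

The first assertion follows, since $\partial_t\delta=1-B^v_t-A^w_t$. For a critical pair of level $k\geq1$, the function $\delta$ is non-negative somewhere and less than $r_k$ somewhere. Its oscillation is $O(r_k)$, by the first assertion and (4.2). The case $k=0$ is clear.

(b) For any word of depth $j$ and length $n$, we claim that
$$|A_{yt}|\le r_j^{-1/2},\qquad\big|\partial_t\log|A_x|\big|\le C_0(n+1)/r_j.\tag{4.5}$$
For $j=0$ this is (M2). Otherwise cut at the first sign of level $j$ and use induction on the length, together with the mirror bounds. As in (a), $\xi_t=O(r_j^{-1/2})$. Hence
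$$\rho_t=O(\xi_t)+B^0_{xt}+A^1_{yt}=O(r_j^{-1/2}).$$
By (4.4),
$$\partial_t\log|A_x|=\partial_t\log|A^0_x|+\partial_t\log|A^1_x|+O(1/r_j),$$
with a constant independent of $C_0$. Since $N\ge2$, the second bound in (4.5) follows if $C_0$ is large.

Next, $A^0_xB^0_y/\rho=O(|P_{w_0}|\,r_j^{1/2})$. So (4.4) also gives
$$A_{yt}=A^0_{yt}+O\big((n(w_0)+1)\,|P_{w_0}|\,r_j^{-1/2}\big).$$
The first Markov word of $w_0$ ends with $b_0$, so $|P_{w_0}|\le C\varepsilon^\alpha$. By Proposition 2(b), the error is at most $\frac12r_j^{-1/2}$. Also $|A^0_{yt}|\le r_{j-1}^{-1/2}\le\frac12r_j^{-1/2}$. This proves (4.5).

For $w$ as in the statement, $n(w)\le Cr_{k+2}^{-\eta/3}$. So $\log|P_w|$ varies on $I_{k+1}$ by at most $Cr_{k+2}^{-\eta/3}r_k^{\eta}<\log2$. ∎

## 5 Regularity and the Number of Children

### 5.1 The Regularity Property

**Definition.** The interval $I_k$ is *regular* if every $k$-bicritical $w\in\mathcal R_k$ satisfies $|P_w|_k\le r_k^\beta$ and $|Q_w|_k\le r_k^\beta$. Let $\Omega_k$ be the event that $I_j$ is regular for all $j<k$.

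**Lemma 3.** *Let $I_j$ be regular and $k\ge j$. Suppose that $v\in\mathcal R_k$ begins with a $j$-critical head and that $|P_v|_k>r_j^\beta$. Then $v$ is in $\mathcal R_j$ and is not $j$-bicritical. Its children, in any later class, are also in $\mathcal R_j$.*

*Proof.* Suppose first that $v\in\mathcal R_j$. By regularity, $v$ does not end with a $j$-critical tail. So no sign of level above $j$ can follow it, and its children are in $\mathcal R_j$. In general, apply this successively to the ancestors of $v$, starting from the head. ∎

Let $\mathcal W_i^+$ be the set of *wide* words: those $v\in\mathcal R_i$ that begin with an $i$-critical head and have $|P_v|_{i+1}>r_{i+2}$. Let $\mathcal W_i^-$ be its mirror image. We shall use three facts.

**(W1)** An admissible proper prefix of a head of level $k$ is a proper prefix of $c_0$, or lies in $\mathcal W_i^+$ for some $i<k$.

**(W2)** If $v\in\mathcal W_i^+$, then $|P_v|\ge r_{i+2}/2$ on $I_{i+1}$.

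**(W3)** If $I_i$ is regular, a word of $\mathcal W_i^+$ is not $i$-bicritical, and its children are in $\mathcal R_i$.

For (W1), take the highest level $i$ of a head with which the prefix begins, and use the minimality of the next head. Fact (W2) is Proposition 3(b). Fact (W3) is Lemma 3, since $r_{i+2}\ge r_i^\beta$.

### 5.2 Counting Descendants

For a descendant $w$ of $v$, put $[w:v]_k=\sup_{I_k}|P_w|/|P_v|\le1$.

**Proposition 4.** *Assume $\Omega_k$.*

*(a) A tail belongs to $\lesssim_k1$ pairs of level $k$. A word has $\lesssim_k1$ children in $\mathcal R_k$.*

*(b) For $v\in\mathcal R_k$, the sum of $[w:v]_k^s$ over its descendants in $\mathcal R_k$ is at most $C$.*

*Proof.* (a) Let $D_k$ be the largest number of pairs that share a tail and a level at most $k$. Then $D_0=1$, and a word has at most $\#\mathcal A+2kD_k$ children in $\mathcal R_k$. We prove by induction that $D_k\le r_k^{-H\eta}$, with $H=4/(1-\beta^{-1/2})$.

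Fix $t\in I_k$, a tail $b$ of level $k\ge1$, and any finite set of heads $c$ paired with it. By (4.2) and Proposition 3(a), $\delta_{b,c}=O(r_{k-1})$. Fix one value of $y$, and one value of $x$ for each $c$. The strips $P_c$ are disjoint, so the graphs of the functions $\Phi_{b,c}$ do not cross. At the point $\xi$ where the lowest of them is maximal, they are all $O(r_{k-1})$. Thus all the $P_c$ meet one segment $J$, horizontal in the entry chart, of length $O(r_{k-1})$.

The parent $v$ of $c$ is in $\mathcal W_i^+$ for some $i<k$. By (W2), $P_v$ contains one of $O(r_k^{-2\eta})$ equally spaced points of $J$, endpoints included. By Lemma 2(d) and Proposition 2(a), each point lies in $O(\log(1/r_k))$ strips that wide. This bounds the number of parents.

Let $j$ be the least level with $r_j^\beta\le r_{k+1}$. Then $j<k$. Lemma 3, applied at level $\min(i,j)$, shows that $c\in\mathcal R_j$. So the number of heads is at most
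$$Cr_k^{-2\eta}\log(1/r_k)\,(\#\mathcal A+2jD_j)\le r_k^{-4\eta}D_j.$$
Either $j=0$, or $r_j>r_k^{(1+\eta)^2/\beta}\ge r_k^{1/\sqrt\beta}$. In both cases the induction closes.

(b) A line of descent alternates runs of steps with children of the form $v\pm c$. By (M4), Proposition 2(a) and part (a), the sum is at most
$$C\sum_{m\ge0}\Big(C\sum_{1\le j\le k}D_j\,r_j^{s/2}\Big)^m\le2C.\qquad∎$$

### 5.3 Transfer to the Parameter

**Proposition 5.**

*(a) $\mathbb E\,[1_{\Omega_l}\,\#\mathcal C_l]\lesssim_l(\varepsilon/r_l)^\chi$.*

*(b) Fix $k\le l$, an interval $I_k$ and a word $w$. Given $I_k$, the probability that $\Omega_l$ holds and $w$ begins with an $l$-critical head is $\lesssim_l(r_l/r_k)^{1-u}$. For ending with an $l$-critical tail, it is $\lesssim_l(r_l/r_k)^{1-s}$.*

*Proof.* Suppose first that $k<l$ and $r_{l+1}\ge r_k^\beta$. Fix an interval $I_k$ on which $\Omega_{k+1}$ holds, and a pair $(b,c)\in\mathcal C_k$.

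Let $\mathcal L(c)$ consist of $c$ and the children of those descendants $v\in\mathcal R_k$ of $c$ that have $|P_v|_k>r_{l+1}$. By Lemma 3, this list lies in $\mathcal R_k$. By the same lemma, it contains every head of level $l$ beginning with $c$, **for every choice of $I_l\subset I_k$**.

Proposition 4 gives $\#\mathcal L(c)\lesssim_k(r_k/r_l)^s$. Only $O(\log(1/r_k))$ members of the list are prefixes of $w$. The mirror list $\mathcal L(b)$ has $\lesssim_k(r_k/r_l)^u$ members.

For a pair in $\mathcal L(b)\times\mathcal L(c)$, we have $\partial_t\delta\ge1/2$ on all of $I_k$. The pair can be in $\mathcal C_l$ only where $\delta=O(r_l)$, which has conditional probability $O(r_l/r_k)$.

So the expected number of members of $\mathcal C_l$ that extend $(b,c)$ is $\lesssim_k(r_k/r_l)^{\chi}$. If we count only those whose head is a prefix of $w$, it is $\lesssim_k(r_l/r_k)^{1-u}$.

For general $k\le l$, divide $[k,l]$ into stages of the greatest length allowed above, starting from $l$, and multiply the conditional expectations. Across each full stage, $\log(1/r_i)$ changes by a factor at least $\sqrt\beta$. The product of the losses is therefore $\lesssim_l1$.

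In (a) we start from the single pair of level $0$. In (b) we start from the pairs of $\mathcal C_k$ whose head is a prefix of $w$. There are $\lesssim_k1$ of them, by the mirror image of Proposition 4(a). ∎

## 6 Parameter Selection

### 6.1 Size of the Critical Locus

Put $\vartheta_k=\varepsilon^\alpha(r_k/\varepsilon)^{u/s}$. The definitions of $\alpha$ and $\sigma$ give
$$\vartheta_k\le r_k^\alpha,\qquad(\varepsilon/r_k)^\chi\le\vartheta_k^{-\sigma},\qquad\varepsilon^{\alpha s}(r_k/\varepsilon)^{1-s}\le\vartheta_k^{s-\sigma},\qquad\vartheta_k\lesssim_k\vartheta_{k+1}.\tag{6.1}$$
Let $Z_k$ be the sum of $|P_w|_k^s$ over all $w\in\mathcal R_k$ that end with a $k$-critical tail.

**Lemma 4.** $\mathbb E\,[1_{\Omega_l}Z_l]\lesssim_l\varepsilon^{\alpha s}(r_l/\varepsilon)^{1-s}$.

*Proof.* By (2.2) and (M4), $Z_0\le C\varepsilon^{\alpha s}$. A word of depth $k\ge1$ descends from a word $w_0\pm c$, where the sign has level $k$ and $w_0$ is counted in $Z_{k-1}$. By Propositions 2 and 4, on $\Omega_k$,
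$$\sum_{w\text{ of depth }k}|P_w|_k^s\le r_k^{s/3}Z_{k-1}.$$

Each such word is determined by $I_k$, so Proposition 5(b) bounds the probability that it is counted in $Z_l$. Let $H$ be the exponent implicit in that proposition, and let $\phi_l$ be the ratio of the two sides in the lemma. Summing over depths, we get
$$\phi_l\le r_l^{-H\eta}\Big(C+\sum_{k=1}^lr_k^{s/4}\phi_{k-1}\Big).$$
By induction, $\phi_l\le2Cr_l^{-H\eta}$. ∎

**Definition.** The interval $I_k$ is *sparse* if
$$\#\mathcal C_k\le r_k^{-H_0\eta}(\varepsilon/r_k)^\chi,\qquad Z_k\le r_k^{-H_0\eta}\,\vartheta_k^{s-\sigma},$$
and the mirror image of the second inequality holds.

By Proposition 5(a), Lemma 4, (6.1) and Markov's inequality, we can fix $H_0$, independent of $\eta$, so that
$$\mathbb P(\Omega_k\text{ holds and $I_k$ is not sparse})\le r_k^\eta.\tag{6.2}$$

### 6.2 Links

In this subsection we assume that $\Omega_k$ holds and that $I_0,\dots,I_k$ are sparse.

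Removing a prefix from an admissible word may leave a word that is not admissible, because some windows reach back into the prefix. Links keep track of these windows.

**Definition.** A *link* from $v\in\mathcal R_k$ is an extension of $v$ to a word $vw\pm c\in\mathcal R_k$ with the following properties. The word $w$ is admissible, the displayed sign has window $(b,c)$, and $w$ is a proper suffix of $b$.

If this window has level $j$, the *weight* of the link is $C_1|P_w|_k\,r_j^{1/2}$. The constant $C_1$ is taken from Proposition 2(a), so that the weight is at least $[vw\pm c:v]_k$.

**Lemma 5.**

*(a) Every descendant of $v$ has the form $v'w$, where $w$ is admissible and $v'$ is obtained from $v$ by a possibly empty chain of links.*

*(b) The $\sigma$-th powers of the weights of the links from $v$ have sum at most $1/2$.*

*Proof.* (a) Write the descendant as $vz$, and let $w$ be the longest admissible prefix of $z$. If $w\ne z$, the next symbol is a sign. Let $(b,c)$ be its window in $vz$. The word $w$ cannot end with $b$, since then $w\pm c$ would be admissible. So $vw\pm c$ is a link from $v$. Repeat from there.

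(b) Let $i<k$. The mirror image of Proposition 4(b) gives $\#\mathcal W_i^-\lesssim_i\#\mathcal C_i\lesssim_i\vartheta_i^{-\sigma}$. Separate the words with $|P_w|_i\le\vartheta_i$ from the others. This gives
$$\sum_{w\in\mathcal W_i^-}|P_w|_i^\sigma\le\vartheta_i^\sigma\,\#\mathcal W_i^-+\vartheta_i^{\sigma-s}Z_i\lesssim_i1.$$
The suffixes of $b_0$ contribute a bounded geometric series. By the mirror image of (W1), for $j\le k$,
$$\sum\big\{|P_w|_k^\sigma:\ w\text{ is an admissible proper suffix of a tail of level }j\big\}\lesssim_j1.\tag{6.3}$$

Given $v$, $w$ and $j$, the tail $b$ is determined, and there are $\lesssim_j1$ choices of $c$ and of the sign. The required sum is thus at most $\sum_jr_j^{\sigma/2-H\eta}\le1/2$. ∎

**Proposition 6.** *Let $v\in\mathcal R_k$. Then $\sum[w:v]_k^\sigma\lesssim_k1$, where $w$ runs over the descendants of $v$ in $\mathcal R_k$ that end with a $k$-critical tail and satisfy $[w:v]_k\ge\vartheta_{k+1}$.*

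*Proof.* Write $w=v'w'$ as in Lemma 5(a). Then $[w:v]_k\le C[v':v]_k|P_{w'}|_k$, so $|P_{w'}|_k\ge\vartheta_{k+1}/C$. By Lemma 5(b), $\sum_{v'}[v':v]_k^\sigma\le2$.

It remains to sum $|P_{w'}|_k^\sigma$. The words $w'$ that are proper suffixes of a $k$-critical tail are covered by (6.3). The others end with such a tail, and contribute at most $C\vartheta_{k+1}^{\sigma-s}Z_k\lesssim_k1$. ∎

### 6.3 Exclusion of Bicritical Words

**Theorem 1.** *The probability that every $I_k$ is regular and sparse tends to one as $\varepsilon\to0$.*

*Proof.* Fix $l$ and put $X=r_l^\beta$. We bound the probability of the following event: $\Omega_l$ holds, $I_0,\dots,I_l$ are sparse, and some $l$-bicritical $w\in\mathcal R_l$ has $|P_w|_l>X$.

The first Markov word of such a $w$ begins with $c_0$ and ends with $b_0$. By (2.2), we may therefore assume that $X<\varepsilon^{1+\alpha}=r_0\vartheta_0$. Let $m$ be the least level with
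$$r_m\vartheta_m\le X.$$
By (6.1) and $\beta\le1+\alpha$, we have $1\le m\le l$.

For $m\le k\le l$, let $\mathcal B_k$ be the set of $k$-bicritical $w\in\mathcal R_k$ with $|P_w|_k>X$. When $k>m$, we also require $w$ to have depth $k$. The set $\mathcal B_k$ depends only on $I_k$, and every offending word belongs to one of these sets. We claim that, under the assumptions of Subsection 6.2,
$$\#\mathcal B_k\cdot(X/r_k)^\zeta\lesssim_kX^{\alpha\kappa/3}.\tag{6.4}$$

*Case 1: $k=m$.* A word $w\in\mathcal B_m$ descends from an $m$-critical head $c$, and $[w:c]_m\ge X/r_m\ge\vartheta_m$. By Proposition 6,
$$\#\mathcal B_m\lesssim_m\#\mathcal C_m\cdot\vartheta_m^{-\sigma}\lesssim_m\vartheta_m^{-2\sigma}.$$
The minimality of $m$ gives $X/r_m\lesssim_m\vartheta_m$. So the left side of (6.4) is $\lesssim_m\vartheta_m^{\zeta-2\sigma}\le\vartheta_m^\kappa$. Finally $\vartheta_m^{1+1/\alpha}\le r_m\vartheta_m\le X$, whence $\vartheta_m\le X^{\alpha/2}$.

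*Case 2: $k>m$.* Let $c$ be the $k$-critical head of $w\in\mathcal B_k$. Let $w_0$ be the part of $w$ before its first sign of level $k$, and let $v$ be the child of $w_0$ from which $w$ descends. Then $w_0\in\mathcal R_{k-1}$ descends from $c$ and ends with a $(k-1)$-critical tail. By Proposition 2(a),
$$[w_0:c]_{k-1}\,[w:v]_k\ge Y:=Xr_k^{-3/2}.$$
Both factors are at most one. So $Y\le1$, and both factors are at least $Y\ge\vartheta_k$.

Apply Proposition 6 at level $k-1$ to the first factor and at level $k$ to the second. There are $\lesssim_k1$ choices of $v$ for each $w_0$. Thus
$$\#\mathcal B_k\lesssim_k\#\mathcal C_k\cdot Y^{-\sigma}\lesssim_kr_k^{-\chi}Y^{-\sigma}.$$
The left side of (6.4) is then
$$\lesssim_kY^{\zeta-\sigma}r_k^{\zeta/2-\chi}\le Y^{\kappa/3}r_k^{\kappa/2}=X^{\kappa/3}.$$
This proves (6.4).

Now condition on $I_k$, and apply to each word of $\mathcal B_k$ the better of the two bounds in Proposition 5(b). The probability that $\Omega_l$ holds and the word is $l$-bicritical is
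$$\lesssim_l(r_l/r_k)^\zeta\le r_l^{1-\beta}(X/r_k)^\zeta.$$
Sum over $\mathcal B_k$ and over $k$. By (6.4), our event has probability
$$\lesssim_lr_l^{1-\beta+\alpha\kappa/3}=r_l^{\alpha\kappa/6}.$$
For small $\eta$, this probability is at most $r_l^\eta$. The mirror event has the same bound.

Consider the first level at which sparseness or regularity fails. With (6.2), the total probability of failure is at most $3\sum_lr_l^\eta$, which tends to $0$. ∎

Call $t$ *good* if all its intervals are regular and sparse. Applying Theorem 1 with $\varepsilon=2^{-n}$ for all large $n$ shows that most parameters are good.

## 7 Stable Curves and Geometric Measures

From now on $t$ is a fixed good parameter, and $\mathcal R=\bigcup_k\mathcal R_k$. Proposition 4(b) and Lemma 5 pass to $\mathcal R$, with widths and weights evaluated at $t$.

A *stable curve* is the intersection of the strips $P_w$ along an infinite line of descent. By Proposition 1, it is a $C^{1+\mathrm{Lip}}$ vertical graph of slope at most $\lambda$, and it is contained in $S$. *Unstable curves* are the mirror images. A stable and an unstable curve in the same rectangle meet at exactly one point, which belongs to $\Lambda$.

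### 7.1 Primes and Transverse Dimension

An admissible word of positive length is *prime* if it is not the concatenation of two such words. A word splits at a letter exactly when that letter is interior to no window. So factorization into primes exists and is unique.

By Lemma 5(a), a prime is obtained from its first step by a chain of links. Hence, by Lemma 5(b),
$$\sum_{w\text{ prime}}|P_w|^\sigma\le C.\tag{7.1}$$
For $d\ge\sigma$, define
$$\Pi(d)=\lim_{m\to\infty}\frac1m\log\sum|P_w|^d,$$
where the sum runs over the products of $m$ primes.

By Proposition 2(a) and (7.1), this limit exists and is finite, convex and strictly decreasing. It is positive at $(\sigma+d_s^0)/2$ by (M4), and non-positive at $s$ by Proposition 4(b). Let $d_s$ be its zero. Then $\sigma+\eta<d_s\le s$. The series $\sum_{\mathcal R}|P_w|^d$ converges for $d>d_s$ and diverges for $d<d_s$.

**Proposition 7.** *Let $\gamma$ be a $C^1$ horizontal graph across a rectangle $R_a$, of slope at most one. The union of the stable curves meets $\gamma$ in a set of Hausdorff dimension $d_s$.*

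*Proof.* If $P_w\subset R_a$, the arc $\gamma\cap P_w$ has length $\asymp|P_w|$. Convergence of the series gives the upper bound.

Let $0<d<d_s$. For arbitrarily small $\varrho$, at least $\varrho^{-d}$ words have width in $[\varrho,2\varrho)$. Add Markov words of bounded length at both ends, so that they all begin and end with $a$. Their widths are still $\asymp\varrho$, so each has a bounded number of prefixes in the family. We can therefore keep $\varrho^{-d}/C$ of them, none a prefix of another.

The products of $m$ of these words cut out of $\gamma$ disjoint arcs of length at least $(\varrho/C)^m$. Give these arcs equal mass. The mass distribution principle bounds the dimension below by $\log(\varrho^{-d}/C)/\log(C/\varrho)$, which tends to $d$. ∎

### 7.2 The Gibbs Measure

We use the following special case of [ILY, Theorem 5.1 and Corollary 5.1], which extends the theory of [MU].

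> Consider a Markov shift on a countable alphabet, in which any two symbols can be joined by a block from a fixed finite set. Let $\psi$ be a positive function on allowed blocks, summable over single symbols, with $\psi(\omega\omega')\asymp\psi(\omega)\psi(\omega')$. Suppose that the sum of $\psi$ over blocks of length $m$ has exponential growth rate zero. Then there is an ergodic invariant probability $\nu$ with $\nu[\omega]\asymp\psi(\omega)$ for all cylinders.

Let $\Sigma$ be the space of bi-infinite sequences $(\omega_i)$ of primes that can be concatenated. Since $K$ is transitive, the joining condition holds. We apply the theorem to $\psi(w)=|P_w|^{d_s}$ and take the natural extension, obtaining a measure $\nu$ on $\Sigma$.

Let $\pi(\omega)\in\Lambda$ be the intersection of the stable curve of $\omega_0\omega_1\cdots$ with the unstable curve of $\cdots\omega_{-2}\omega_{-1}$. By Lemma 2(d), the orbit of this point determines all its windows, and hence the junctions between its primes. So $\pi$ is injective, and it conjugates the shift to the first return map of $g$ to $\pi(\Sigma)$. The return time is $n(\omega_0)$.

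**Proposition 8.** *We have $\pi_*\nu(P_w)\asymp|P_w|^{d_s}$ for every $w\in\mathcal R$, and the return time is integrable. Spreading $\pi_*\nu$ along orbits and normalizing gives an ergodic $g$-invariant probability $\mu^+$. Its Lyapunov exponents satisfy $\lambda^-<0<\lambda^+$, and its entropy is $d_s\lambda^+$.*

*Proof.* The lower bound on $\pi_*\nu(P_w)$ is given by the cylinder of the prime factors of $w$.

For the upper bound, let $\pi(\omega)\in P_w$, and let $w^*$ be the shortest product $\omega_0\cdots\omega_{m-1}$ that begins with $w$. Write $w^*=v'w'$ by Lemma 5(a). By unique factorization, $v'$ is also such a product, so $w^*=v'$. Thus $w^*$ is obtained from $w$ by links. By Lemma 5(b), the sum of $|P_{w^*}|^{d_s}$ over all possibilities is at most $2|P_w|^{d_s}$.

By Proposition 2(b), (7.1) and $d_s>\sigma+\eta$, both $n(\omega_0)$ and $\log|P_{\omega_0}|$ are integrable. So $\mu^+$ is well defined and ergodic, and the partition by $\omega_0$ has finite entropy.

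Put $w_m=\omega_0\cdots\omega_{m-1}$ and $\bar n=\int n(\omega_0)\,d\nu$. By (4.1) and the ergodic theorem, almost surely
$$\lambda^+=\lim\frac{-\log|P_{w_m}|}{m\bar n},\qquad\lambda^-=\lim\frac{\log|Q_{w_m}|}{m\bar n}.$$
Both widths are at most $C\lambda^m$, so $\lambda^-<0<\lambda^+$.

The Shannon–McMillan–Breiman theorem gives $h(\nu)=d_s\lambda^+\bar n$. Abramov's formula then gives the entropy of $\mu^+$. ∎

## 8 The Rest of the Invariant Set

### 8.1 Points That Belong to No Child

For $(b,c)\in\mathcal C_i$, let $E_{b,c}$ be the part of $Q_b\cap G^{-1}P_c$ in the exit chart. Fix the outer coordinates in $\Phi_{b,c}$. This function is $O(r_i)$ on $E_{b,c}$ by (4.2), and its maximum is $O(r_i)$ by Proposition 3(a). Since $\Phi''\le-3/2$ and $|Q_b|\le Cr_i$,
$$\operatorname{diam}E_{b,c}\le Cr_i^{1/2},\qquad\operatorname{area}E_{b,c}\le Cr_i^{3/2}.\tag{8.1}$$

We say that $z\in S$ *stops at* $v\in\mathcal R$ if it lies in $P_v$ but in the strip of no child of $v$. Its orbit must then make a passage just after $v$. We denote the point of arrival by $z'$.

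**Lemma 6.** *Suppose that $z$ stops at $v$, and that $v$ is not a proper suffix of $b_0$. Then there are $i\ge0$ and $(b,c)\in\mathcal C_i$ such that $v\in\mathcal W_i^-$, $v$ ends with $b$, and $z'\in P_c$.*

*Proof.* By Lemma 2(d), $v$ ends with $b_0$. Also $z'\in P_{c_0}$. Let $i$ be the highest level with a pair $(b,c)\in\mathcal C_i$ such that $v$ ends with $b$ and $z'\in P_c$. There is a highest level because $|Q_v|>0$. Consider the following statement.

$(*_k)$ *A point of $S$ in the strip of a $k$-critical head lies in the strip of a head of level $k+1$ that begins with it.*

We first show that $(*_i)$ implies $v\in\mathcal W_i^-$. Suppose not, and run through the admissible suffixes of $v$, starting from $b$. By the mirror image of (W3), the first one outside $\mathcal W_i^-$ is in $\mathcal R_i$. It is therefore a tail $b'$ of level $i+1$.

By $(*_i)$, $z'$ lies in the strip of a head $c'$ such that $(b',c')$ is a pair of level $i+1$. This pair is not discarded, since our orbit gives a zero of $\Phi_{b',c'}$. It is not a window, since then $z$ would lie in one of the strips $P_{v\pm c'}$. So it is critical, contrary to the choice of $i$.

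It remains to prove $(*_k)$, which we do by induction on $k$. Suppose a point of $S$ stops at some $v\in\mathcal W_k^+$. As $v$ begins with $c_0$, it is not a suffix of $b_0$, so its level $i$ is defined as above. By (W3), $v$ is not $k$-bicritical, so $i<k$. By induction, $v\in\mathcal W_i^-$. But $v$ is $i$-bicritical, contrary to the mirror image of (W3).

Thus no point stops at a word of $\mathcal W_k^+$. Starting from a $k$-critical head, we can pass to children containing the given point until we leave $\mathcal W_k^+$. By (W3) we stay in $\mathcal R_k$, so the word we reach is a head of level $k+1$. ∎

### 8.2 Dimension Along Unstable Curves

**Proposition 9.** *For every unstable curve $\gamma$, the set $\gamma\cap\Lambda$ has Hausdorff dimension $d_s$. The points of this set whose forward orbit meets no stable curve form a set of dimension at most $\sigma$.*

*Proof.* Write $\gamma=\bigcap_mQ_{v_m}$, where each $v_m$ is a proper suffix of the next. Let $z\in\gamma\cap\Lambda$ lie on no stable curve, and let $w$ be the longest word with $z\in P_w$. There are two cases.

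*Case 1: the point $g^{-n(v_m)}z$ stops at $v_mw$ for every $m$.* Since $|Q_{v_mw}|\to0$, the levels given by Lemma 6 tend to infinity, by (W2). So, for every $i$, the point $g^{n(w)}z$ lies in some $E_{b,c}$ with $(b,c)\in\mathcal C_i$. The tail $b$ is determined by $\gamma$, $w$ and $i$, and there are $\lesssim_i1$ choices of $c$. By (8.1), the points in this case form a set of dimension at most $2H\eta<\sigma$.

*Case 2: for some $m$, that point lies in the strip of a child $v_mw\pm c$.* By the maximality of $w$, this is a link from $v_m$, and from all later $v_m$ too. At the end of the link, the orbit of $z$ is on the unstable curve $\bigcap_mQ_{v_mw\pm c}$. We repeat the discussion there.

Consider a chain of $j$ links, leading from $v_m$ to $v_m'$ for large $m$. The points of $\gamma$ that follow it form an arc, which an iterate of $g$ maps onto an unstable curve. The horizontal leaves of $Q_{v_m}$ converge to $\gamma$ in $C^1$. Along them, this iterate expands by a factor $\asymp|P_{v_m}|/|P_{v_m'}|$. So the length of the arc is at most $C$ times the product of the weights.

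By Lemma 5(b), the $\sigma$-th powers of these lengths have sum at most $C2^{-j}$. Hence the points that follow infinitely many links form a set of dimension at most $\sigma$.

Every other point is mapped into one of countably many unstable curves, where it lies on a stable curve or falls under Case 1. Proposition 7 now gives the result. ∎

### 8.3 Area of the Stable Set

**Theorem 2.** *For a good parameter, $W^s(\Lambda)$ and $W^u(\Lambda)$ have zero area.*

*Proof.* Since $\sum_{\mathcal R}|P_w|<\infty$, the union of the stable curves has zero area. By Lemma 1, it suffices to treat the points $z_0\in S$ whose forward orbit avoids this union.

Such a point stops at a word $v_0$. The point $z_1=z_0'$ stops at a word $v_1$, and so on. For $j\ge1$, the word $v_j$ begins with $c_0$, so Lemma 6 applies. It gives a level $i_j$ such that $v_j\in\mathcal W^-_{i_j}$ and $v_{j+1}$ begins with an $i_j$-critical head.

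By (W3), $v_{j+1}$ is not $i_{j+1}$-bicritical. Therefore $i_{j+1}>i_j$, and $v_{j+1}$ is $i_j$-bicritical. Lemma 3 and (W2) give
$$|P_{v_{j+1}}|\le r_{i_j}^\beta,\qquad|Q_{v_j}|\ge\tfrac12r_{i_j+2}.$$
So the ratio $|Q_{v_j}|/|P_{v_{j+1}}|$ exceeds any given constant if $\varepsilon$ is small.

Fix $m\geq1$ and put $i=i_m$. Let $n$ be the time from $z_1$ to the end of $v_m$. By (4.1),
$$|\det Dg^n(z_1)|\ge C^{-m}\prod_{j=1}^m\frac{|Q_{v_j}|}{|P_{v_j}|}\ge C^{-1}r_{i+2}.$$
The mirror image of Proposition 2(b) gives $n\le C\sum_{j\le m}r_{i_j+2}^{-\eta/3}\le r_i^{-\eta}$. Thus $z_1$ belongs to infinitely many of the sets
$$T_i=\bigcup_{n\le r_i^{-\eta}}\ \bigcup_{(b,c)\in\mathcal C_i}\big\{z:\ g^nz\in E_{b,c},\ |\det Dg^n(z)|\ge C^{-1}r_{i+2}\big\}.$$

By a change of variables, (8.1) and sparseness,
$$\operatorname{area}T_i\lesssim_i\#\mathcal C_i\cdot r_i^{1/2}\lesssim_ir_i^{1/2-\chi}.$$
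Since $\chi<1/2$, these areas are summable. By the Borel–Cantelli lemma, the possible points $z_1$ form a null set, and so do all their preimages. The unstable set is the mirror case. ∎

The basin of an attractor contained in $\Lambda$ would be a subset of $W^s(\Lambda)$ of positive area. So there is no attractor, and likewise no repellor. Collecting Theorems 1 and 2 and Propositions 1, 7, 8 and 9, we obtain the Main Theorem in its detailed form.

**Theorem 3.** *Assume (H1)–(H4). For most $t$, there are a number $d_s\in(0,1)$ and a family of affine-like iterates $g_t^{n(w)}:P_w\to Q_w$, with a uniform cone condition and bounded distortion, such that the following hold.*

1. *The stable curves defined by the family have transverse dimension $d_s$.*
2. *The set $\Lambda_t$ meets each unstable curve in dimension $d_s$. Outside a subset of smaller dimension, every point of this intersection has an iterate on a stable curve.*
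3. *There is an induced Markov map on a subset of $\Lambda_t$, with an invariant probability that gives mass $\asymp|P_w|^{d_s}$ to each $P_w$. This probability spreads to an ergodic $g_t$-invariant probability with exponents $\lambda^-<0<\lambda^+$ and entropy $d_s\lambda^+$.*
4. *The same statements hold for $g_t^{-1}$, with the strips $Q_w$ and a number $d_u$.*
5. *$W^s(\Lambda_t)$ and $W^u(\Lambda_t)$ have zero area, and $\Lambda_t$ contains no attractor and no repellor.*
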